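\documentclass[11pt]{article}

\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\def\Ex{{\mathbb E}}
\def\Prob{{\mathbb P}}
\def\er{{\mathbb R}}
\def\zet{{\mathbb Z}}
\def\ve{\varepsilon}
\def\ind{\mathbf{1}}
\def\calB{\mathcal{B}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calG{\mathcal{G}}
\def\calR{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Norms of Non-homogeneous Rademacher Matrices\\ between Spaces with Unconditional Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a universal constant, the expected operator norm of a weighted Rademacher matrix acting between any two spaces with unconditional norms. The estimate involves only moments of linear forms in a single row or column, taken at a random order. In this way $mn$ signs are replaced by $m+n$ exponential variables, and no cancellations remain. By conditioning we obtain a two-sided bound for all matrices with independent centered entries. We also show that the same formula holds for entries with regularly growing moments and for multilinear polynomials of any degree.
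\end{abstract}

\section{Introduction and main results}

Operator norms of random matrices are best understood when the entries are i.i.d.\ Gaussian. Chevet's theorem \cite{Che} then gives a two-sided bound for every pair of normed spaces. It reduces the matrix to two random vectors, one indexed by the rows and one by the columns. For entries that are independent but not identically distributed, sharp bounds have been found for particular norms. Latała, van Handel and Youssef \cite{HLY} proved that for independent centered Gaussian entries
\begin{equation}
\label{eq:HLY}
\Ex\|X\|_{\ell_2\to\ell_2}\sim \Ex\max_i\Big(\sum_jX_{ij}^2\Big)^{1/2}+\Ex\max_j\Big(\sum_iX_{ij}^2\Big)^{1/2}.
\end{equation}
The conjectures of \cite{GHLP,APSS} on the $\ell_p\to\ell_q$ norms of such matrices were settled in \cite{LaSt2,PT}. A candidate proof with constants independent of $p\leq 2\leq q$ is given in \cite{BMM}.

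Rademacher matrices $X_{ij}=a_{ij}\ve_{ij}$, where the $\ve_{ij}$ are independent random signs, are more fundamental, since every matrix with independent symmetric entries is a mixture of them. They are also harder. Seginer \cite{Se} showed that for them \eqref{eq:HLY} can fail by a factor $\log^{1/4}n$. Latała and Świątkowski \cite{LS} found a better lower bound for the spectral norm, conjectured that it is sharp, and confirmed this up to $\log\log n$ for circulant weights. Latała \cite{La} proved their conjecture for $0$-$1$ weights, and up to $\log\log\log n$ for all weights. Meller \cite{Me} treated more general entries up to a power of $\log\log n$.

In this paper we deal with all weights and all unconditional norms at once, and lose no logarithms. A norm on $\er^n$ is \emph{unconditional} if it is invariant under changes of signs of the coordinates. The notation $f\lesssim g$ means that $f\leq Cg$ with a universal constant $C$, and $f\sim g$ means that $f\lesssim g\lesssim f$. Subscripts list parameters on which the constant may depend. The symbol $\|\cdot\|_p$ stands for the $L_p$-norm of a random variable and for the $\ell_p$-norm of a vector.

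Throughout, $\eta_1,\eta_2,\ldots$ are independent r.v's with
\[
\Prob(\eta_i>p)=\exp(1-p),\qquad p\geq 1.
\]
For an $m\times n$ random matrix $X$ and spaces $E=(\er^n,\|\cdot\|_E)$, $F=(\er^m,\|\cdot\|_F)$ put
\[
\calR(X;E,F):=\Ex\sup_{\|t\|_E\leq 1}\bigg\|\bigg(\Big\|\sum_{j}X_{ij}t_j\Big\|_{\eta_i}\bigg)_{i\leq m}\bigg\|_F .
\]
Here the $L_p$-norm is computed first and then $p=\eta_i$ is substituted, so the expectation is taken only over $\eta_1,\ldots,\eta_m$. Our main result is a non-homogeneous Rademacher counterpart of Chevet's theorem.

\begin{theorem}
\label{thm:main}
Let $(a_{ij})$ be a real $m\times n$ matrix and $X_{ij}=a_{ij}\ve_{ij}$. If the norms of $E$ and $F$ are unconditional, then
\begin{equation}
\label{eq:main}
\Ex\|X\|_{E\to F}\sim \calR(X;E,F)+\calR(X^T;F^*,E^*).
\end{equation}
\end{theorem}

The moments appearing in $\calR$ are explicit. By \cite{Hi,HK}, for $p\geq 1$,
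\begin{equation}
\label{eq:Hit}
\Big\|\sum_jx_j\ve_j\Big\|_p\sim\kappa_p(x):=\max_{\|b\|_\infty\leq 1,\ \|b\|_2^2\leq p}\sum_jb_jx_j
\sim\sum_{j\leq p}x_j^*+\sqrt p\Big(\sum_{j>p}(x_j^*)^2\Big)^{1/2},
\end{equation}
where $x_1^*\geq x_2^*\geq\ldots$ are the numbers $|x_j|$ in decreasing order. Hence, in the Rademacher case,
\[
\calR(X;E,F)\sim\Ex\max\Big\{\big\|(b_{ij}|a_{ij}|)\big\|_{E\to F}\colon\ 0\leq b_{ij}\leq 1,\ \sum_jb_{ij}^2\leq\eta_i\ \text{ for all }i\Big\}.
\]
Thus each row receives a random budget, and we look for the largest nonnegative matrix that these budgets allow.

\medskip
\noindent
{\bf Remark.} For $\ell_p\to\ell_q$ norms the constants in \eqref{eq:main} do not depend on $p,q\in[1,\infty]$. For the spectral norm our estimate has a different shape from the one conjectured in \cite{LS}, and we do not derive that conjecture here.

\medskip

Since the weights are arbitrary, Theorem \ref{thm:main} applies to every distribution of the entries.

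\begin{corollary}
\label{cor:all}
Let $X_{ij}$ be independent centered r.v's, independent of $(\eta_i)$. If the norms of $E$ and $F$ are unconditional, then
\[
\Ex\|X\|_{E\to F}\sim
\Ex\sup_{\|t\|_E\leq 1}\Big\|\big(\kappa_{\eta_i}((X_{ij}t_j)_j)\big)_i\Big\|_F
+\Ex\sup_{\|s\|_{F^*}\leq 1}\Big\|\big(\kappa_{\eta_j}((X_{ij}s_i)_i)\big)_j\Big\|_{E^*}.
\]
\end{corollary}

Under the moment condition used in \cite{LS}, the randomness of the moduli $|X_{ij}|$ can be removed as well.

\begin{theorem}
\label{thm:regular}
Let $X_{ij}$ be independent centered r.v's with $\|X_{ij}\|_{2p}\leq\alpha\|X_{ij}\|_p$ for all $p\geq 1$. Then \eqref{eq:main} holds for all unconditional norms, with constants depending only on $\alpha$.
\end{theorem}

For Gaussian entries with variances $a_{ij}^2$ and Euclidean norms we have $\calR\sim\Ex\max_j(\sum_i\eta_ia_{ij}^2)^{1/2}$, so Theorem \ref{thm:regular} contains \eqref{eq:HLY}. A comparison of the Gaussian spectral norm with a process having one variable per row, with an additional error term, appears in the work of van Handel \cite{vH}.

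The lower bound in \eqref{eq:main} is a rearrangement inequality in the spirit of Lorentz \cite{Lo}. For the upper bound we estimate the information needed to describe the array $(a_{ij}s_it_j)$ to a given accuracy, where $(s,t)$ is the pair at which the norm is attained. There are two steps. First, the variables $\eta_i$ pay for naming the rows and columns that matter. Second, a rounded array of this form is determined by its row and column sums, so the rest of the description is cheap.

Several ingredients have predecessors. Lemma \ref{lem:chain} is the usual truncated chaining for Bernoulli processes \cite{BL,Ta}, written in terms of mutual information as in \cite{AAV,Liu}. Lemma \ref{lem:vertex} is related to the selector theorem of Park and Pham \cite{PP}, and the planting and resampling in its proof follow an idea of \cite{MNSZ}. Lemma \ref{lem:chow} is a variant of the uniqueness theorems of Chow \cite{Cho} and Birch \cite{Bi}.

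\medskip

\textbf{Organization of the paper.} Theorem \ref{thm:main} and Corollary \ref{cor:all} are proved in Section \ref{sec:proofs}. Section \ref{sec:det} contains a deterministic form of the estimate and an example. In Section \ref{sec:ext} we prove Theorem \ref{thm:regular} and its version for multilinear polynomials.

\section{Proofs of main results}
\label{sec:proofs}

It is convenient to treat rows and columns alike. Let $V$ be a finite set of \emph{vertices} and let $\calE$ be a family of nonempty subsets of $V$, called \emph{edges}, each with at most $d$ elements. Let $(X_e)_{e\in\calE}$ be independent centered r.v's and let $T\subset\er^V$ be bounded and nonempty. Put $t_e:=\prod_{v\in e}t_v$ and
\[
S_v(t):=\sum_{e\ni v}X_et_e,\qquad
Z:=\Ex\sup_{t\in T}\Big|\sum_{e\in\calE}X_et_e\Big|,\qquad
M:=\Ex\sup_{t\in T}\sum_{v\in V}\|S_v(t)\|_{\eta_v}.
\]
We call $T$ unconditional if it is closed under changes of signs of the coordinates.

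For a matrix, $V$ consists of the rows and the columns, the edges are the pairs (row, column), and $T$ is the product of the unit balls of $F^*$ and $E$. Then $Z=\Ex\|X\|_{E\to F}$, and $M$ is within a factor $2$ of the right-hand side of \eqref{eq:main}. So we have to compare $Z$ and $M$. By approximation we may assume that $T$ is finite and contains $0$.

\subsection{The lower bound}

\begin{proposition}
\label{prop:lower}
Suppose that $T$ is unconditional, the $X_e$ are symmetric, and each linear combination $S$ of the $X_e$ satisfies $\|S\|_{2p}\leq\gamma\|S\|_p$ for $p\geq 1$. Then $M\lesssim_\gamma dZ$.
\end{proposition}

\begin{proof}
Fix $U\subset V$ and for $v\in U$ put $S_v^U(t):=\sum_{e\colon e\cap U=\{v\}}X_et_e$. These processes are independent, and changing the sign of $t_v$ changes the sign of $S^U_v$ only. Jensen's inequality and unconditionality give
\begin{equation}
\label{eq:low1}
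Z\geq\Ex\max_{t\in T}\sum_{v\in U}|S_v^U(t)|.
\end{equation}
Let $b:=\log(4\gamma^2)\geq1$ and $q_{v,t}(z):=\frac12\|S_v^U(t)\|_{z/b}\ind_{\{z\geq b\}}$. By the Paley--Zygmund inequality,
\[
\Prob(|S_v^U(t)|\geq q_{v,t}(z))\geq\exp(-z),\qquad z\geq 0.
\]
For any $A\colon T\to\er$, the function $g(z):=\max_t(A(t)+q_{v,t}(z))$ is nondecreasing, and $\max_t(A(t)+|S_v^U(t)|)\geq g(z)$ with probability at least $\exp(-z)$. So this maximum stochastically dominates $g(\zeta)$, where $\zeta$ is standard exponential. We may therefore replace the terms of \eqref{eq:low1}, one at a time, by $q_{v,t}(\zeta_v)$ with independent standard exponential $\zeta_v$.

As a process in $t$, $q_{v,t}(\zeta_v)$ has the law of $\frac12\delta_v\|S_v^U(t)\|_{1+\zeta_v/b}$, where $\delta_v$ is an independent Bernoulli variable with mean $\exp(-b)$. Jensen's inequality in $(\delta_v)$ and the moment assumption yield
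\[
Z\gtrsim_\gamma\Ex\max_{t\in T}\sum_{v\in U}\|S_v^U(t)\|_{\eta_v}.
\]
Now let $U$ contain each vertex independently with probability $1/d$. Given $v\in U$, an edge $e\ni v$ appears in $S_v^U$ with probability $(1-1/d)^{|e|-1}\geq 1/3$. By Jensen's inequality and the contraction principle \cite[Theorem 4.4]{LT}, the average of $\ind_{\{v\in U\}}\|S_v^U(t)\|_p$ is at least $\|S_v(t)\|_p/(3d)$. Averaging the last display over $U$ finishes the proof.
\end{proof}

\subsection{The upper bound}

We write $H$ for entropy, $I$ for mutual information and $D$ for relative entropy, and use their standard properties \cite{PW}. Besides the chain rule and data processing, we need the bound $I(\theta;Y)\leq\Ex D(\mathrm{law}(Y|\theta)\,\|\,Q)$, valid for every law $Q$. We also need the following consequence of the Donsker--Varadhan formula. If $\ve$ is a Rademacher vector and $\Delta$ is a bounded random vector, dependent on $\ve$ in any way, then
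\begin{equation}
\label{eq:DV}
\Ex\langle\Delta,\ve\rangle\leq I(\Delta;\ve)+\tfrac12\Ex\|\Delta\|_2^2.
\end{equation}
Sums over $k$ run over $\zet$ unless stated otherwise.

\begin{lemma}
\label{lem:chain}
Let $h$ be a random vector in $\er^\calE$ with finitely many values, and let $\ve$ be a Rademacher vector on the same probability space. Suppose that for each $k\in\zet$ there is a random vector $y^k$, jointly distributed with $h$, such that
\[
I(h;y^k)+\Ex\sum_e\min\{4^k(h_e-y^k_e)^2,1\}\leq\rho_k.
\]
Then $\Ex\langle h,\ve\rangle\lesssim\sum_k2^{-k}\rho_k$.
\end{lemma}

\begin{proof}
Take $k_0<k_1$ with $\|h\|_\infty\leq 2^{-k_0}$ and consider only $k_0\leq k\leq k_1$. Redefine $y^{k_0}:=0$ and $y^{k_1}:=h$. This adds at most $2^{k_0}\Ex\|h\|_2^2+2^{-k_1}H(h)$ to $\sum_k2^{-k}\rho_k$, which is as small as we wish. We realize the $y^k$ so that, given $h$, they are independent of each other and of $\ve$.

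Put $\delta_{k,e}:=\min\{4^k(h_e-y^k_e)^2,1\}$. Let $\tau_e$ be the first $k<k_1$ with $|y_e^{k+1}-y_e^k|>2^{1-k}$, and let $\tau_e:=k_1$ if there is none. Then
\[
h_e=\sum_{k=k_0}^{k_1-1}\Delta_e^k+(h_e-y_e^{\tau_e}),\qquad \Delta_e^k:=(y_e^{k+1}-y_e^k)\ind_{\{k<\tau_e\}}.
\]
The vector $\Delta^k$ is a function of $(y^j)_{j\leq k+1}$, so $I(\Delta^k;\ve)\leq\sum_{j\leq k+1}\rho_j$. Moreover $4^k(\Delta_e^k)^2\leq 4(\delta_{k,e}+\delta_{k+1,e})$. Applying \eqref{eq:DV} to $2^k\Delta^k$ we get
\[
\sum_k\Ex\langle\Delta^k,\ve\rangle\leq 3\sum_k2^{-k}\sum_{j\leq k+1}\rho_j\lesssim\sum_k2^{-k}\rho_k.
\]
If $\tau_e=k_1$, the remainder vanishes. Otherwise there is a first $j$ with $|h_e-y_e^j|>2^{-j}$, and $k_0<j\leq\tau_e+1$. Since $\delta_{j,e}=1$,
\[
|h_e-y_e^{\tau_e}|\leq 2^{1-j}+\sum_{k=j-1}^{\tau_e-1}2^{1-k}\leq 10\cdot2^{-j}\leq10\sum_k2^{-k}\delta_{k,e}.
\]
It remains to sum over $e$ and take expectations.
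\end{proof}

Next we choose the vertices that matter at each scale. Let $\Theta$ be a finite set, and let functions $m_{v,k}\colon\Theta\to[0,\infty)$, $v\in V$, $k\in\zet$, satisfy
\begin{equation}
\label{eq:mass}
m_{v,k}\leq m_{v,k+1}\leq 4m_{v,k},\qquad m_{v,k}=O(4^k)\ \text{ as }k\to-\infty.
\end{equation}
For $\vartheta\in\Theta$, $p\geq1$ and a random element $\theta$ of $\Theta$ define
\begin{align*}
Y_v(\vartheta,p)&:=\sum_k2^{-k}\min\{m_{v,k}(\vartheta),p\},\\
R_k(\theta)&:=\inf_J\Big\{I(\theta;J)+\Ex|J|+\Ex\sum_{v\notin J}m_{v,k}(\theta)\Big\}.
\end{align*}
The infimum is over random sets $J\subset V$ jointly distributed with $\theta$.

\begin{lemma}
\label{lem:vertex}
For every random $\theta$ and every function $A\colon\Theta\to\er$,
\[
\frac1{72}\sum_k2^{-k}R_k(\theta)+\Ex A(\theta)\leq\Ex\max_{\vartheta\in\Theta}\Big(A(\vartheta)+\sum_vY_v(\vartheta,\eta_v)\Big).
\]
\end{lemma}

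\begin{proof}
\emph{Step 1.} We couple $\theta$ with i.i.d.\ standard exponential variables $\zeta_v^k$, $v\in V$, $k\in\zet$, so that
\begin{equation}
\label{eq:step1}
\sum_k2^{-k}R_k(\theta)\leq24\sum_k2^{-k}G_k,\qquad G_k:=\Ex\sum_v\min\{m_{v,k}(\theta),1+\zeta_v^k\}.
\end{equation}
Choose $k_0$ with $m_{v,k_0}\leq1$ for all $v$. For $k\leq k_0$ let $J_k:=\emptyset$ and let $\zeta^k$ be independent of everything else. Let $\calF_{k_0}$ be the trivial $\sigma$-field. For $k>k_0$ define inductively
\[
x_v^k:=m_{v,k}(\theta)\ind_{\{v\notin J_{k-1}\}},\qquad z^k:=x^k+\xi^k,\qquad\calG_k:=\sigma(\calF_{k-1},z^k),
\]
where $\xi^k$ is a fresh vector of independent standard exponential variables. Using fresh randomness, draw $\tilde x^k$ from the conditional law of $x^k$ given $\calG_k$. Put
\[
\zeta^k:=z^k-\tilde x^k,\qquad \calF_k:=\sigma(\calG_k,\tilde x^k),\qquad
J_k:=J_{k-1}\cup\{v\colon\ \Prob(x_v^k>1|\calG_k)\geq1/2\}.
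\]
Given $\calF_{k-1}$, the pairs $(\tilde x^k,z^k)$ and $(x^k,z^k)$ have the same law. Hence $\zeta^k$ has the law of $\xi^k$ and is independent of $\calF_{k-1}$. It is $\calF_k$-measurable, so all the $\zeta_v^k$ are independent.

Let $v\notin J_k$ and $k>k_0$. Given $\theta$ and $\calG_k$, we have $\tilde x_v^k\leq1$ with probability at least $1/2$, and then $1+\zeta_v^k\geq z_v^k\geq m_{v,k}(\theta)$. Therefore
\[
\Ex\sum_{v\notin J_k}m_{v,k}(\theta)\leq2G_k,
\]
and this is obvious for $k\leq k_0$. By Markov's inequality, $\Ex|J_k\setminus J_{k-1}|\leq2\sum_v\Prob(x_v^k>1)\leq2G_k$.

For a fixed vector $x\geq0$, the law of $x+\xi^k$ has relative entropy $\|x\|_1$ with respect to the law of $\xi^k$. So, by \eqref{eq:mass},
\[
I(\theta;z^k|\calF_{k-1})\leq\Ex\sum_{v\notin J_{k-1}}m_{v,k}(\theta)\leq8G_{k-1},
\]
while $I(\theta;\tilde x^k|\calG_k)=0$. The chain rule gives $I(\theta;J_k)\leq8\sum_{j\leq k}G_j$. Altogether $R_k(\theta)\leq12\sum_{j\leq k}G_j$, which implies \eqref{eq:step1}.

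\emph{Step 2.} We show that for each $v$ and each $B\colon\Theta\to\er$,
\begin{equation}
\label{eq:step2}
\Ex\max_\vartheta\Big(B(\vartheta)+\sum_k2^{-k}\min\{m_{v,k}(\vartheta),1+\zeta_v^k\}\Big)\leq\Ex\max_\vartheta\big(B(\vartheta)+3Y_v(\vartheta,\eta_v)\big).
\end{equation}
Let $\theta^*$ attain the maximum on the left and put $\mu_k:=m_{v,k}(\theta^*)$. For $i=1,2,\ldots$ the events $\{\mu_k>i\}$ increase with $k$. So there is an event $\Omega_i$ of probability $\exp(1-i)$ such that for all $k$
\[
\Prob(\{\mu_k>i\}\cap\Omega_i)=\min\{\Prob(\mu_k>i),\exp(1-i)\}\geq\Prob(\mu_k>i,\ 1+\zeta_v^k>i).
\]
Let $N$ be the largest $i$ for which $\Omega_i$ occurs. Then $\Prob(N\geq i)\leq\exp(2-i)$, so we may realize $\eta_v$ with $N\leq1+\eta_v$. For every $k$,
\begin{align*}
\Ex\min\{\mu_k,1+\zeta_v^k\}&\leq\Ex\min\{\mu_k,1\}+\sum_{i\geq1}\Prob(\{\mu_k>i\}\cap\Omega_i)\\
&\leq\Ex\min\{\mu_k,1\}+\Ex\min\{\mu_k,N\}\leq3\Ex\min\{\mu_k,\eta_v\}.
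\end{align*}
Thus the left-hand side of \eqref{eq:step2} is at most $\Ex(B(\theta^*)+3Y_v(\theta^*,\eta_v))$, and \eqref{eq:step2} follows.

To conclude, note that
\[
3\Ex A(\theta)+\sum_k2^{-k}G_k\leq\Ex\max_\vartheta\Big(3A(\vartheta)+\sum_v\sum_k2^{-k}\min\{m_{v,k}(\vartheta),1+\zeta_v^k\}\Big).
\]
Apply \eqref{eq:step2} conditionally to one vertex after another, and use \eqref{eq:step1}.
\end{proof}

The product structure of $t_e$ enters the upper bound through the following observation.

\begin{lemma}
\label{lem:chow}
Let $f_e\colon[0,\infty)\to[0,\infty)$ be nondecreasing with $f_e(0)=0$, and let $n_e(t):=f_e(|t_e|)$. If $t,t'\in\er^V$ satisfy $\sum_{e\ni v}n_e(t)=\sum_{e\ni v}n_e(t')$ for every $v$, then $n_e(t)=n_e(t')$ for every $e$.
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices at which the common sum is positive. Then $t_v,t_v'\neq0$ for $v\in U$, and $n_e(t)=n_e(t')=0$ unless $e\subset U$. Hence
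\[
\sum_{e\subset U}(n_e(t)-n_e(t'))\log\frac{|t_e|}{|t'_e|}
=\sum_{v\in U}\log\frac{|t_v|}{|t'_v|}\sum_{e\ni v}(n_e(t)-n_e(t'))=0.
\]
Each term on the left is nonnegative, and it is positive if $n_e(t)\neq n_e(t')$.
\end{proof}

For a vector $x$ and $p\geq1$ put
\[
\varphi_k(x):=\sum_j\log(1+4^kx_j^2),\qquad K_p(x):=\sum_k2^{-k}\min\{\varphi_k(x),p\}.
\]
Summing geometric series we see that for $r\geq0$,
\begin{equation}
\label{eq:sums}
\sum_k2^{-k}\log^i(1+4^kr^2)\lesssim r\quad(i=1,2),\qquad\sum_k2^{-k}\min\{4^kr^2,p\}\lesssim r\sqrt p.
\end{equation}
Consequently,
\begin{equation}
\label{eq:K}
\|x\|_2\lesssim K_1(x)\leq K_p(x)\lesssim\Big\|\sum_jx_j\ve_j\Big\|_p\leq\|x\|_1.
\end{equation}
For the first inequality take the term with $1/4<4^k\|x\|_2^2\leq1$. For the third, apply the first bound in \eqref{eq:sums} to the $\lfloor p\rfloor$ largest coordinates and the second to the Euclidean norm of the rest, and use \eqref{eq:Hit}.

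Until the end of Section \ref{sec:det} we take $X_e=a_e\ve_e$, $\Theta=T$ and
\begin{equation}
\label{eq:defm}
h_e(t):=a_et_e,\qquad h^v(t):=(h_e(t))_{e\ni v},\qquad m_{v,k}(t):=\varphi_k(h^v(t)).
\end{equation}
These functions satisfy \eqref{eq:mass}, and $Y_v(t,p)=K_p(h^v(t))$.

\begin{lemma}
\label{lem:code}
Let $\theta\in T$ and $J\subset V$ be jointly distributed, and let $k\in\zet$. There is a random vector $y$, vanishing on the edges not contained in $J$, such that
\[
I(\theta;y)+4^k\Ex\sum_{e\subset J}(h_e(\theta)-y_e)^2\lesssim I(\theta;J)+\Ex|J|+\Ex\sum_v\log(1+4^k\|h^v(\theta)\|_2^2).
\]
\end{lemma}

\begin{proof}
Let $u=(u_e)$ be uniform on $[0,1)^\calE$ and independent of $(\theta,J)$. Put
\[
n_e(t):=\lfloor4^kh_e(t)^2+u_e\rfloor\ind_{\{e\subset J\}}.
\]
Let $W(t,u)$ list, for every $v\in J$, the integer $\sum_{e\ni v}n_e(t)$ and the sign of $t_v$, with zero counted as positive. Write $W:=W(\theta,u)$. An integer $i\geq0$ can be encoded with $O(\log(i+2))$ bits, and the mean of $\sum_{e\ni v}n_e(t)$ over $u$ is at most $4^k\|h^v(t)\|_2^2$. By Jensen's inequality,
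\[
H(W|J,u)\lesssim\Ex|J|+\Ex\sum_v\log(1+4^k\|h^v(\theta)\|_2^2).
\]
Let $\theta'$ be a conditionally independent copy of $\theta$ given $(J,u,W)$, and put $y_e:=h_e(\theta')\ind_{\{e\subset J\}}$. Then $I(\theta;y)\leq I(\theta;J,u,W)\leq I(\theta;J)+H(W|J,u)$. The signs of $\theta$ and $\theta'$ agree on $J$, so
\[
4^k\sum_{e\subset J}(h_e(\theta)-y_e)^2\leq Q(\theta,\theta'):=4^k\sum_{e\subset J}|h_e(\theta)^2-h_e(\theta')^2|.
\]
It remains to prove that $\Ex Q(\theta,\theta')\leq H(W|J,u)$.

We argue conditionally on $J$. Let $\nu$ be the law of $\theta$, and let $\pi(t,u)$ be the $\nu$-measure of $\{t'\colon W(t',u)=W(t,u)\}$. The triple $(\theta,\theta',u)$ has density $\ind_{\{W(t,u)=W(t',u)\}}/\pi(t,u)$ with respect to $\nu\otimes\nu\otimes du$. By Lemma \ref{lem:chow}, $W(t,u)=W(t',u)$ forces $n_e(t)=n_e(t')$ for all $e$. For fixed $t,t'$, the set of such $u$ therefore has measure at most
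\[
\prod_{e\subset J}\big(1-4^k|h_e(t)^2-h_e(t')^2|\big)_+\leq\exp(-Q(t,t')).
\]
Hence $\Ex[\pi(\theta,u)\exp Q(\theta,\theta')]\leq1$, and Jensen's inequality gives
\[
\Ex Q(\theta,\theta')\leq-\Ex\log\pi(\theta,u)=H(W|u).\qedhere
\]
\end{proof}

\begin{proposition}
\label{prop:upper}
Let $\theta$ be a point of $T$ at which $\langle h(t),\ve\rangle$ is maximal. Then
\[
Z\lesssim\sum_k2^{-k}R_k(\theta)\lesssim\Ex\max_{t\in T}\sum_vK_{\eta_v}(h^v(t))\lesssim M.
\]
Here $T$ need not be unconditional, and the constants do not depend on $d$.
\end{proposition}

\begin{proof}
Since $0\in T$, we have $Z\leq2\Ex\langle h(\theta),\ve\rangle$. For every set $J$,
\[
\sum_{e\not\subset J}\min\{4^kh_e(t)^2,1\}\leq2\sum_{v\notin J}m_{v,k}(t).
\]
By Lemma \ref{lem:code}, we may thus apply Lemma \ref{lem:chain} to $h(\theta)$ with
\[
\rho_k\lesssim R_k(\theta)+\Ex\sum_v\log(1+4^k\|h^v(\theta)\|_2^2).
\]
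In view of \eqref{eq:sums}, this gives $Z\lesssim\sum_k2^{-k}R_k(\theta)+\Ex\sum_v\|h^v(\theta)\|_2$. Since $R_k(\theta)\geq\Ex\sum_v\min\{m_{v,k}(\theta),1\}$, the first term dominates the second by \eqref{eq:K}. The other two inequalities follow from Lemma \ref{lem:vertex} with $A=0$ and from \eqref{eq:K}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:all}]
By \eqref{eq:Hit}, Rademacher sums satisfy the assumption of Proposition \ref{prop:lower} with a universal $\gamma$. So Propositions \ref{prop:lower} and \ref{prop:upper} give the theorem. For independent centered entries, symmetrization \cite[Lemma 6.3]{LT} yields $\Ex\|X\|_{E\to F}\sim\Ex\|(X_{ij}\ve_{ij})\|_{E\to F}$. Apply the theorem conditionally on $X$ and use \eqref{eq:Hit}.
\end{proof}

\section{Deterministic estimates}
\label{sec:det}

The same proof gives a two-sided bound with no random variables in it. It resembles a majorizing measure bound, but the measures live on sets of rows and columns rather than on the index set. We keep the notation \eqref{eq:defm}. For a sequence $\mu=(\mu_k)_{k\in\zet}$ of probability measures on the family of subsets of $V$ put
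\[
\psi_k(\mu_k,t):=-\log\sum_{J\subset V}\mu_k(J)\exp\Big(-|J|-\sum_{v\notin J}m_{v,k}(t)\Big),\qquad
\Psi(\mu,t):=\sum_k2^{-k}\psi_k(\mu_k,t).
\]

\begin{proposition}
\label{prop:det}
For every bounded unconditional set $T$,
\[
Z\lesssim\inf_\mu\sup_{t\in T}\Psi(\mu,t)\lesssim dZ.
\]
\end{proposition}

\begin{proof}
Let $T_0\subset T$ be finite and let $\theta$ be a random element of $T_0$. By the Gibbs variational principle, $\psi_k(\mu_k,t)$ is the minimum over laws $P$ of
\[
D(P\|\mu_k)+\sum_JP(J)\Big(|J|+\sum_{v\notin J}m_{v,k}(t)\Big).
\]
Also $I(\theta;J)=\min_{\mu_k}\Ex D(\mathrm{law}(J|\theta)\,\|\,\mu_k)$. Hence $R_k(\theta)=\min_{\mu_k}\Ex\psi_k(\mu_k,\theta)$, and the first inequality follows from Proposition \ref{prop:upper}. (Adjoining $0$ to $T$ is harmless, as $\Psi(\mu,0)\leq\Psi(\mu,t)$ for all $t$.)

For the second, choose $k_0$ with $m_{v,k_0}\leq1$ on $T_0$ for all $v$. For $k\leq k_0$ the choice $\mu_k=\delta_\emptyset$ is optimal for every $t\in T_0$. Such sequences $\mu$ form a compact convex set, on which $\Psi(\cdot,t)$ is convex and continuous. The minimax theorem, Lemma \ref{lem:vertex} and \eqref{eq:K} give
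\[
\min_\mu\max_{t\in T_0}\Psi(\mu,t)=\max_{\mathrm{law}(\theta)}\sum_k2^{-k}R_k(\theta)\leq CM.
\]
So the closed sets $\{\mu\colon\Psi(\mu,t)\leq CM\}$, $t\in T$, have the finite intersection property, and by compactness they have a common point. Finally $M\lesssim dZ$ by Proposition \ref{prop:lower}.
\end{proof}

Simpler bounds follow if one accepts a logarithm. Let
\[
\sigma:=\sup_{\|t\|_E\leq1}\Big\|\big(\|(a_{ij}t_j)_j\|_2\big)_i\Big\|_F+\sup_{\|s\|_{F^*}\leq1}\Big\|\big(\|(a_{ij}s_i)_i\|_2\big)_j\Big\|_{E^*}.
\]
We have $\|x\|_2\leq\kappa_p(x)\leq\sqrt p\|x\|_2$ and $\Ex\max_{i\leq N}\eta_i\lesssim\log(N+1)$. Therefore Theorem \ref{thm:main} shows that for all unconditional norms
\begin{equation}
\label{eq:log}
\sigma\lesssim\Ex\|(a_{ij}\ve_{ij})\|_{E\to F}\lesssim\sigma\sqrt{\log(m+n)}.
\end{equation}

\medskip
\noindent
{\bf Example.} Let $(a_{ij})$ be block diagonal with $N$ blocks of ones, each of size $b\times b$. Consider the largest spectral norm of an $r\times r$ submatrix of $X$, where $r\leq b$. It equals $\|X\|_{F^*\to F}$, where $\|x\|_F$ is the Euclidean norm of the $r$ largest coordinates of $x$. In $\calR$ it suffices to consider unit vectors $t$ with at most $r$ nonzero coordinates. For such vectors $\kappa_p(t)\leq\sqrt{\min\{p,r\}}\,\|t\|_2$, with equality if $t$ is constant on $r$ coordinates. So the best $t$ is of this form and lies in one block, and
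\[
\Ex\|X\|_{F^*\to F}\sim\Ex\max_U\Big(\sum_{i\in U}\min\{\eta_i,r\}\Big)^{1/2}\sim\min\Big\{r,\sqrt{r\log(2b/r)+\log N}\Big\}.
\]
Here $U$ runs over the sets of $r$ rows from a common block. The case $r=b$ is Seginer's example \cite{Se}. The case $N=1$, $r\sim\log b$ shows that the logarithmic factor in \eqref{eq:log} is optimal.

\section{Extensions}
\label{sec:ext}

We return to general coefficients $X_e$ and assume that
\begin{equation}
\label{eq:reg}
\|X_e\|_{2p}\leq\alpha\|X_e\|_p\qquad\text{for all }e\in\calE,\ p\geq1.
\end{equation}
The next result contains Theorem \ref{thm:regular}. It also covers injective norms of random tensors of order $d$ over spaces with unconditional norms.

\begin{theorem}
\label{thm:poly}
Let $X_e$ be independent centered r.v's satisfying \eqref{eq:reg}, and let $T\subset\er^V$ be bounded and unconditional. Then
\[
\Ex\sup_{t\in T}\Big|\sum_{e\in\calE}X_e\prod_{v\in e}t_v\Big|\sim_{\alpha,d}\Ex\sup_{t\in T}\sum_{v\in V}\Big\|\sum_{e\ni v}X_e\prod_{u\in e}t_u\Big\|_{\eta_v}.
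\]
The upper bound holds for every bounded $T$.
\end{theorem}

By symmetrization we may assume that the $X_e$ are symmetric. We need two facts about moments. First, by \cite[Lemma 4.1]{LaSt}, every linear combination $S$ of the $X_e$ satisfies
\begin{equation}
\label{eq:doubling}
\|S\|_{2p}\lesssim_\alpha\|S\|_p
\end{equation}
for $p\geq2$. H\"older's inequality extends this to $p\geq1$. Second, if $\calE'$ is a set of edges containing $v$, $p_e\geq1$ and $\sum_{e\in\calE'}p_e\leq p$, then
\begin{equation}
\label{eq:knap}
\sum_{e\in\calE'}|t_e|\|X_e\|_{p_e}\leq16\alpha^2\|S_v(t)\|_p.
\end{equation}
Indeed, by the Paley--Zygmund inequality, $X_et_e\geq\frac12|t_e|\|X_e\|_{p_e}$ with probability at least $(8\alpha^2)^{-p_e}$. These events are independent, and the $L_p$-norm of the sum over $\calE'$ is at most $\|S_v(t)\|_p$.

\begin{proof}[Proof of Theorem \ref{thm:poly}]
The lower bound follows from Proposition \ref{prop:lower} and \eqref{eq:doubling}. To prove the upper bound we condition on the moduli $|X_e|$, and then control the edges on which they are atypically large. In this proof the implicit constants may depend on $\alpha$ and $d$.

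\emph{Step 1: good and bad edges.} Let $c_{e,l}:=3\|X_e\|_{2^l}$, so that $c_{e,l}\leq\alpha^lc_{e,0}$. Let $L_e$ be the least $l\geq0$ with $|X_e|\leq c_{e,l}$. By Markov's inequality,
\begin{equation}
\label{eq:level}
\Prob(L_e\geq l)\leq\exp(-2^{l-1}),\qquad l\geq1.
\end{equation}
Fix a large $l_1$, and if $L_e>l_1$ redefine $L_e:=\infty$. It suffices to bound, uniformly in $l_1$, the quantity $Z'$ obtained from $Z$ by replacing $X_e$ with $X_e\ind_{\{L_e<\infty\}}$. The quantities $S_v$ and $M$ still refer to the original variables.

Put $w_e:=c_{e,L_e}|t_e|$, with $w_e:=0$ if $L_e=\infty$. Proposition \ref{prop:upper}, applied conditionally on $(|X_e|)$, gives
\begin{equation}
\label{eq:cond}
Z'\lesssim\Ex\max_{t\in T}\sum_vK_{\eta_v}((w_e)_{e\ni v}).
\end{equation}
Let $\Theta$ be the finite set of all pairs $(t,L)$, and let $\theta$ be the random pair in which $t$ attains this maximum. All the objects below are functions on $\Theta$, and in expectations they are evaluated at $\theta$.

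If $w_e>0$, define $k_e\in\zet$ by $2^{L_e-k_e}\leq w_e<2^{L_e-k_e+1}$. Put
\begin{align*}
\calE(l,k)&:=\{e\colon\ c_{e,l}|t_e|\geq2^{l-k}\},& D_v(l,k)&:=|\{e\in\calE(l,k)\colon\ e\ni v\}|,\\
g^v&:=(c_{e,0}t_e)_{e\ni v},& N_v(l,k)&:=|\{e\ni v\colon\ w_e>0,\ L_e=l,\ k_e=k\}|.
\end{align*}
Then
\begin{equation}
\label{eq:degree}
N_v(l,k)\leq D_v(l,k)\leq\alpha^{2l}4^k\|g^v\|_2^2,
\end{equation}
and, by \eqref{eq:K} and Jensen's inequality,
\begin{equation}
\label{eq:g}
\|g^v\|_2\lesssim K_p(g^v)\lesssim\|S_v(t)\|_p,\qquad p\geq1.
\end{equation}

Let $l_0=l_0(\alpha,d)\geq1$ be an integer to be chosen in Step 2. Call a triple $(v,l,k)$ \emph{bad} if
\[
l\geq l_0\qquad\text{and}\qquad N_v(l,k)>(2\alpha)^{-2l}D_v(l,k).
\]
Let $\calB$ be the set of edges $e$ with $w_e>0$ such that $(v,L_e,k_e)$ is bad for some $v\in e$. Write $w(\calB):=\sum_{e\in\calB}w_e$.

For all $l\geq0$, at most $(2\alpha)^{2l_0-2l}D_v(l,k)$ edges $e\ni v$ outside $\calB$ have $(L_e,k_e)=(l,k)$. For fixed $e$ and $l$, the numbers $2^{l-k}$ with $e\in\calE(l,k)$ are bounded, in decreasing order, by $2^{-i}\alpha^lc_{e,0}|t_e|$, $i=0,1,\ldots$. Hence for every $j$,
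\begin{align*}
\varphi_j((w_e)_{e\ni v,\,e\notin\calB})&\lesssim\sum_{l\geq0}(2\alpha)^{-2l}\sum_kD_v(l,k)\log(1+4^{j+l-k+1})\\
&\leq\sum_{l\geq0}(2\alpha)^{-2l}\,4\alpha^{2l}\sum_{i\geq0}\varphi_{j-i}(g^v)\lesssim\sum_{i\geq0}\varphi_{j-i}(g^v).
\end{align*}
It follows that $K_p((w_e)_{e\ni v,\,e\notin\calB})\lesssim K_p(g^v)$. The functional $K_p$ is subadditive on vectors with disjoint supports, so \eqref{eq:cond}, \eqref{eq:g} and \eqref{eq:K} give
\begin{equation}
\label{eq:goodbad}
Z'\lesssim M+\Ex w(\calB).
\end{equation}
To estimate the last term we use Lemma \ref{lem:vertex} with
\[
m_{v,k}:=\sum_{e\in\calB,\,e\ni v}2^{L_e}\min\{4^{k-k_e},1\}.
\]
These functions satisfy \eqref{eq:mass}. From now on $R_k$ and $Y_v$ refer to them.

\emph{Step 2: bad edges carry information.} We claim that
\begin{equation}
\label{eq:badinfo}
\Ex w(\calB)\lesssim\sum_k2^{-k}R_k(\theta)+M.
\end{equation}
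Fix $k$ and a random set $J$ jointly distributed with $\theta$. Let $\calB_k:=\{e\in\calB\colon k_e=k\}$, and let $G$ be the set of edges $e\in\calB_k$ contained in $J$, each labelled by $L_e$. For a set of edges let $\lambda(\cdot)$ be the sum of $2^{L_e}$ over this set. Then
\[
\lambda(\calB_k)\leq\lambda(G)+\sum_{v\notin J}m_{v,k}.
\]
By \eqref{eq:level} and independence, the value of $G$ confines $L$ to a set of probability at most $\exp(-\lambda(G)/2)$. Therefore
\begin{equation}
\label{eq:luck}
\tfrac12\Ex\lambda(G)\leq I(L;G)\leq I(\theta;J)+H(G|J).
\end{equation}

We bound $H(G|J)$ by describing $G$ to a decoder who knows $J$. Let $V_l\subset J$ be the union of the edges of $G$ with label $l$, and let $\Lambda_v:=\{l\colon v\in V_l\}$. The description has three parts, each written in a prefix code.
\begin{enumerate}
\item For each $v\in J$ we give the set $\Lambda_v$. This takes $\lesssim1+\sum_{l\in\Lambda_v}l$ bits.
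\item For each $v\in J$ and $l\in\Lambda_v$ we give the number of edges $e\in\calE(l,k)$ with $v\in e\subset V_l$. By \eqref{eq:degree} this takes $\lesssim l+\log(1+4^k\|g^v\|_2^2)$ bits. Lemma \ref{lem:chow}, applied with $f_e(x)=\ind_{\{c_{e,l}x\geq2^{l-k},\ e\subset V_l\}}$, shows that the decoder now knows all edges of $\calE(l,k)$ contained in $V_l$.
\item For each $v\in J$ and $l\in\Lambda_v$ we say whether $(v,l,k)$ is bad. If it is, we indicate which of the edges found at $v$ in part 2 belong to $G$ with label $l$. This is a choice of at most $N=N_v(l,k)$ objects out of at most $D=D_v(l,k)$. Since the triple is bad, it takes $\lesssim N\log(3D/N)\lesssim lN$ bits.
\end{enumerate}
Every edge of $G$ is indicated in part 3, so the description determines $G$.

All edges counted by a bad triple $(v,l,k)$ lie in $\calB_k$. Hence both $\sum_v\sum_{l\in\Lambda_v}l$ and the sum of $lN_v(l,k)$ over bad triples are at most $d\sum_{e\in\calB_k}L_e$. Moreover, for $x\geq0$,
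\[
|\Lambda_v|\,x\leq\tfrac12|\Lambda_v|^2+\tfrac12x^2\leq\sum_{l\in\Lambda_v}l+x^2.
\]
Thus, with $C_0=C_0(\alpha,d)$ independent of $l_0$,
\[
H(G|J)\leq C_0\,\Ex\Big(|J|+\sum_v\log^2(1+4^k\|g^v\|_2^2)+\sum_{e\in\calB_k}L_e\Big).
\]
Choose $l_0$ so that $4C_0l\leq2^l$ for $l\geq l_0$. The last sum then contributes at most $\frac14\Ex\lambda(\calB_k)$. We insert this into \eqref{eq:luck} and optimize over $J$ to obtain
\[
\Ex\lambda(\calB_k)\lesssim R_k(\theta)+\Ex\sum_v\log^2(1+4^k\|g^v\|_2^2).
\]
Since $w(\calB)\leq2\sum_k2^{-k}\lambda(\calB_k)$, estimate \eqref{eq:badinfo} follows from \eqref{eq:sums} and \eqref{eq:g}.

\emph{Step 3: absorption.} Let $W_v:=\sum_{e\in\calB,\,e\ni v}w_e$. We show that on $\Theta$, for all $p,\beta\geq1$,
\begin{equation}
\label{eq:absorb}
Y_v(\cdot,p)\leq C_1\big(\|S_v(t)\|_{\beta p}+\beta^{-1/2}W_v\big),\qquad C_1=C_1(\alpha).
\end{equation}
Order the edges of $\calB$ containing $v$ by increasing $k_e$, and let $\calE'$ be the longest initial segment with $\lambda(\calE')\leq\beta p$. By \eqref{eq:knap}, its contribution to $Y_v$ is at most
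\[
3\sum_{e\in\calE'}2^{L_e-k_e}\leq3\sum_{e\in\calE'}w_e\lesssim\|S_v(t)\|_{\beta p}.
\]
If other edges remain, let $k^*$ be the value of $k_e$ at the first of them. These edges contribute at most $4^k2^{-k^*}W_v$ to $m_{v,k}$, and so, by \eqref{eq:sums}, at most a constant times $(p2^{-k^*}W_v)^{1/2}$ to $Y_v$. By the maximality of $\calE'$,
\[
\beta p<\sum_{e\in\calB,\,e\ni v,\,k_e\leq k^*}2^{L_e}\leq2^{k^*}W_v.
\]
Thus $p2^{-k^*}\leq W_v/\beta$, which proves \eqref{eq:absorb}.

We have $\sum_vW_v\leq d\,w(\calB)$. Apply Lemma \ref{lem:vertex} with $A:=-C_1d\beta^{-1/2}w(\calB)$. By \eqref{eq:absorb} and \eqref{eq:doubling},
\[
\frac1{72}\sum_k2^{-k}R_k(\theta)\leq C_1d\beta^{-1/2}\,\Ex w(\calB)+C(\alpha,\beta)M.
\]
The expectation $\Ex w(\calB)$ is finite because $\Theta$ is finite. For $\beta=\beta(\alpha,d)$ large enough, this inequality and \eqref{eq:badinfo} give $\Ex w(\calB)\lesssim M$. Together with \eqref{eq:goodbad} this completes the proof.
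\end{proof}

\noindent
{\bf Remark.} Neither assumption of Theorem \ref{thm:poly} can be dropped. If $\calE$ consists of $n$ disjoint pairs, $X_e=\ve_e$ and $T=\{(1,\ldots,1)\}$, then $Z\sim\sqrt n$ and $M=2n$. If there is a single edge, $T=[-1,1]^V$, and $X_e$ is a random sign with probability $q$ and zero otherwise, then $Z=q$ and $M\gtrsim\sqrt q$.

\end{document}
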